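\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\qi}{{\mathbf i}}
\newcommand{\qj}{{\mathbf j}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cK}{{\mathcal K}}

\begin{document}

\title[Parameter Rigid Isometric Extensions]{Parameter Rigid Isometric Extensions in Every Dimension from Six On}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A nonsingular vector field $X$ on a closed manifold is parameter rigid
if every smooth function is the sum of a constant and the $X$-derivative
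of a smooth function. On orientable 3-manifolds this forces the flow to be
a Kronecker flow. We show that the corresponding statement fails in every
dimension $n\geq 6$, even among isometric extensions of Kronecker flows.
For each $d\geq3$ we construct a smooth quasi-periodic ${\rm SO}(4)$-cocycle
whose flow on $\T^d\times S^3$ is parameter rigid.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds, maps and vector fields below are of class $C^\infty$, and
$\T=\R/\Z$. Let $\varphi^t$ be the flow of a nonsingular vector field $X$
on a closed manifold $M$.

\begin{definition}
We call $\varphi^t$ {\em parameter rigid} (or cohomology free) if every
function $f$ on $M$ can be written as $f=X(u)+c$, with $u$ a function and
$c$ a constant.
\end{definition}

The classical examples are the Kronecker flows on $\T^d$ with Diophantine
frequency vector. A. Katok \cite{K} conjectured that up to smooth conjugacy
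there are no others. This is equivalent, see \cite{F}, to the conjecture of
Greenfield and Wallach \cite{GW} on globally hypoelliptic vector fields.
It was proved for orientable 3-manifolds by Matsumoto \cite{M}, Forni
\cite{F} and Kocsard \cite{Ko}. It also holds on tori \cite{LS,RH}, on
nilmanifolds \cite{S}, and for homogeneous flows \cite{FFR}.

In any dimension a parameter rigid flow fibers over a Diophantine flow on
the torus of dimension $b_1(M)$ \cite{RH}. The simplest such fibrations are
the isometric extensions. Avila, Fayad and Kocsard \cite{AFK} found isometric
extensions of Liouville rotations whose only invariant distribution is the
volume. On the other hand Karaliolios \cite{Ka} showed that almost reducible
cocycles yield no parameter rigid extension. We show that parameter rigid
isometric extensions exist nevertheless, already in dimension six.

Let $G=S^3$ be the group of unit quaternions, and $\g$ its Lie algebra, the
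imaginary quaternions.

\begin{theorem} \label{t1}
For every $d\geq3$ there are a Diophantine vector $\hat\omega\in\R^d$ and
maps $a^+,a^-:\T^d\to\g$ such that the flow on $\T^d\times G$ given by
\begin{equation} \label{flow}
\dot\theta=\hat\omega,\qquad \dot g=a^+(\theta)\,g-g\,a^-(\theta)
\end{equation}
is parameter rigid.
\end{theorem}

\begin{corollary} \label{c1}
The conjectures of Katok and of Greenfield and Wallach fail in every
dimension $n\geq6$. For every $n\geq5$ there is a diffeomorphism $\phi$ of
$\T^{n-3}\times S^3$ such that every function has the form
$u\circ\phi-u+c$.
\end{corollary}

Flows in dimensions four and five are beyond the reach of our method. It
needs three frequencies in the base, and two commuting transitive actions
on the fiber.

The construction is a renormalization. At each scale the left and the right
cocycle are conjugated to much slower ones. Each conjugacy sweeps out the
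Haar measure of $G$, except during a time window in which it is used to
produce the slower cocycle. The two windows are disjoint. Hence at every
moment one of the two sides equidistributes the fiber, and smoothed Birkhoff
integrals decay faster than any power of the time. Parameter rigidity
requires consecutive scales to be polynomially related, so the smoothness of
the limit cannot come from fast approximation as in \cite{AK}. It comes from
an economical encoding of each scale in the preceding one
(Proposition \ref{p1}).

Several ingredients have predecessors. Conjugation by equidistributed loops
is used in \cite{AFK}, renormalization of cocycles in $G$ in \cite{Kr}, and
two mechanisms acting in turn in \cite{Fa}. The realization of prescribed
dynamics as a renormalization is the theme of \cite{BGH}. No result of these
papers is needed in the proofs.

\section{General facts and the choice of frequencies}

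Put $\delta=1/1000$ and fix a large even integer $N_0$. Let $N_{j+1}$ be the
largest even integer not exceeding
$$
N_j^{3/2}\ \ {\rm if}\ \ j\equiv0 \pmod 3,\qquad N_j^{9/10}\ \ {\rm otherwise},
$$
and let $Q_j=N_0\cdots N_{j-1}$. Since $\frac32(\frac9{10})^2>1$, the numbers
$\log N_j$ grow geometrically. Thus $\sum 1/N_j$ is small, and
$Q_{j+i}=N_j^{O(1)}$ for each fixed $i$.

Our objects depend on $j$, and all estimates refer to $j\to\infty$, uniformly
in the other parameters. We write $O(N_j^{-\infty})$ for a quantity that is
$O(N_j^{-A})$ for every $A$. A matrix valued function on a torus is
{\em negligible} if each of its $C^r$-norms is $O(N_j^{-\infty})$. It has
{\em frequency} $\leq\Lambda$ if
$$
|\partial^\alpha f|\leq C_\alpha\,(N_j^{o(1)}\Lambda)^{|\alpha|}
\quad\mbox{for all multi-indices }\alpha .
$$
Quaternions are regarded as complex $2\times2$ matrices, and $\pi_\ell$ is the
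irreducible representation of $G$ of dimension $\ell+1$. The {\em modes} of a
trigonometric polynomial $f$ are the integral covectors that occur in it, and
$\|f\|$ is the sum of the operator norms of its coefficients.
\\[2mm]
(1) {\em For maps into a unitary group, frequencies add under products, and
composition with $\pi_\ell$ multiplies the frequency by $\ell$. A map of
frequency $\leq\Lambda$, where $1\leq\Lambda\leq N_j^{O(1)}$, differs
negligibly from its Fourier truncation to the modes $|q|\leq N_j^\delta\Lambda$.
A map of supremum norm $O(N_j^{-\infty})$ is negligible if each of its
$C^r$-norms is $N_j^{O(1)}$.}

\smallskip
The first statement is the Leibniz rule. The constants do not depend on the
number of factors, because undifferentiated factors have norm one. Note that
$\pi_\ell\subset\pi_1^{\otimes\ell}$. The other two statements follow from
integration by parts and from interpolation.
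\\[2mm]
(2) {\em There is a map $\beta:\T^6\to G$ sending the Lebesgue measure to the
Haar measure. In particular $\int\pi_\ell\circ\beta=0$ for all $\ell\geq1$.}

\smallskip
Take a Morse function $f:\T^4\to[0,1]$ attaining each of the values $0$ and
$1$ once. For each other critical value $a$, choose four disjoint small boxes
around regular points of $f^{-1}(a)$. In them create pairs of critical points
of indices $(0,1)$, $(1,2)$, $(2,3)$, $(3,4)$, each pair having the values
$(a,a')$, with one and the same $a'$ slightly above $a$. Now every critical
level in $(0,1)$ contains points of indices $1$, $2$, $3$, and a point of
index $0$ or $4$. So there are weights $w_p>0$ on the critical points such that
$\sum w_p(-i)^{{\rm ind}\,p}=0$ on each of these levels.

Choose a positive smooth density that equals $w_p\,dx$ in Morse coordinates
near each critical point $p$. As $\xi\to+\infty$, a cut-off neighborhood of $p$
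contributes
$$
-\pi^2\xi^{-2}e^{i\xi f(p)}\,w_p(-i)^{{\rm ind}\,p}+O(\xi^{-\infty})
$$
to $\int e^{i\xi f}$. These terms cancel on each interior level. Hence the
image measure has a smooth density on $(0,1)$, which is positive because every
level has regular points. Near the end points this density is a constant
multiple of $t$, respectively of $1-t$. After normalization, Moser's theorem
\cite{Mo} lets us assume that our density on $\T^4$ is the Lebesgue measure.
If $\Phi$ is the distribution function of $f$, then
$u=\arcsin\sqrt{\Phi\circ f}$ is smooth, and $\sin^2u$ is uniformly
distributed in $[0,1]$. Therefore we may take
$$
\beta(\psi)=e^{2\pi\psi_5\qi}\,e^{u(\psi_1,\dots,\psi_4)\qj}\,e^{2\pi\psi_6\qi}
=\cos u\; e^{2\pi(\psi_5+\psi_6)\qi}+\sin u\; e^{2\pi(\psi_5-\psi_6)\qi}\,\qj .
$$

\smallskip
Next let $t_0,y_0,z_0$ be the standard coordinates of $\T^3$, regarded also as
integral covectors. Define the {\em coordinates of level $j$} by
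\begin{equation} \label{coord}
t_{j+1}=z_j,\qquad y_{j+1}=y_j-N_jz_j,\qquad z_{j+1}=t_j-N_jy_j .
\end{equation}
Conversely $y_j=y_{j+1}+N_jt_{j+1}$ and $t_j=z_{j+1}+N_jy_{j+1}+N_j^2t_{j+1}$.
So each triple is a basis of $\Z^3$, and the cones $\{t_j,y_j,z_j\geq0\}$ in
$\R^3$ decrease. Choose $\omega\neq0$ in their intersection. Then
$t_j(\omega)>0$ for all $j$, and we normalize $t_0(\omega)=1$. Put
$$
\tau_j=1/t_j(\omega),\qquad b_j=\tau_j\,y_j(\omega),\qquad
c_j=\tau_j\,z_j(\omega)=\tau_j/\tau_{j+1}.
$$
We have
\begin{equation} \label{bc}
c_j^{-1}=N_j^2+N_jb_{j+1}+c_{j+1},\qquad b_j=(N_j+b_{j+1})\,c_j .
\end{equation}
In particular $b_j\leq N_j^{-1}$, $c_j\leq N_j^{-2}$ and $\tau_j=N_j^{O(1)}$.
From now on, the norm $|q|$ of a covector $q$ on $\T^3$ is taken in level $0$.
\\[2mm]
(3) {\em For $j\geq1$ we have $|t_j|\leq CQ_{j-1}$ and $|y_j|,|z_j|\leq CQ_j$.
If $q=pt_j+my_j+nz_j$, then}
$$
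|m|+|n|\leq C\left(|q|/Q_j+|p|/N_{j-1}\right).
$$

\smallskip
In fact $Y_j=y_j/Q_j$ and $Z_j=z_j/Q_j$ satisfy $Y_{j+1}=-Z_j+Y_j/N_j$ and
$Z_{j+1}=-Y_j+t_j/Q_{j+1}$. By induction the pair $(Y_j,Z_j)$ stays, up to sign
and order, within $C\sum1/N_i$ of $(y_0,z_0)$. Since $t_j=z_{j-1}$, both
assertions follow.

\smallskip
For $d\geq3$ put $\hat\omega=(\omega,\gamma_1,\dots,\gamma_{d-3})$, where
$\gamma_\nu$ is the sum of the $t_i(\omega)$ over $i\equiv\nu \pmod{d-3}$. Given
$(q,\tilde q)\in\Z^3\times\Z^{d-3}$, extend $\tilde q$ periodically to a sequence
$(\tilde q_i)_{i\geq0}$, which is zero if $d=3$. Put
$q^{(j)}=q+\sum_{i\leq j}\tilde q_it_i$. If $|q|+|\tilde q|\leq R$, then
\begin{equation} \label{extra}
|q^{(j)}|\leq CRQ_{j-1},\qquad
|(q,\tilde q)(\hat\omega)-q^{(j)}(\omega)|\leq 2R/\tau_{j+1}.
\end{equation}
(4) {\em The vector $\hat\omega$ is Diophantine.}

\smallskip
Suppose that $N_{j-1},N_j\geq C'R$ for a large constant $C'$, and that
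$|(q,\tilde q)(\hat\omega)|\leq1/(4\tau_j)$. The components $(p,m,n)$ of
$q^{(j)}$ in level $j$ satisfy $|p+mb_j+nc_j|\leq1/2$ by (\ref{extra}), and
$|m|+|n|\leq C(R+|p|)/N_{j-1}$ by (3). Hence $m=n=0$, and then $p=0$. If this
happens for $d-2$ consecutive values of $j$, then $\tilde q=0$ and $q=0$.
For $R\geq2$ one can find such consecutive values with $N_{j-1},N_j\geq C'R$
and $\tau_j\leq R^{O(1)}$. This proves (4).

\section{The renormalization step}

Let $\partial$ be the derivative along $\omega$. For $F:\T^3\to G$ and
$a:\T^3\to\g$ write
$$
F\star a=(\partial F)F^{-1}+FaF^{-1}.
$$
This is the action of conjugacies on generators of cocycles. Given a generator
of low frequency in level $j+1$, we shall conjugate it, up to a negligible
error, to a generator of low frequency in level $j$.

\bigskip
\noindent
{\bf Words.} Fix a partition of unity $\chi_1+\chi_2=1$ on $\T$, and functions
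$g_1,g_2:\T\to\R$ with $g_\nu(y)\equiv y\pmod 1$ on the support of $\chi_\nu$.
An {\em axis} is one of the two pairs $(Z,E)=(\qi,\qj),(\qj,\qi)$. For real
$m,n,h$ put
$$
A_y(m,h)=\prod_{\nu=1}^2\Big(e^{\pi mg_\nu(y)Z}\,e^{h\chi_\nu(y)E}\,
e^{-\pi mg_\nu(y)Z}\Big),\qquad
\Gamma(m,n,h)=A_y(m,h)A_z(-n,h)^{-1}.
$$
We call each parenthesis, and its inverse, a {\em triple}. If $h=0$, it equals $1$.
If $m$ is an integer, the parenthesis equals $\exp(h\chi_\nu(y)e^{2\pi myZ}E)$.
Therefore
\begin{equation} \label{gamma}
\Gamma(m,n,\pi/2)=e^{2\pi(my+nz)Z}\qquad(m,n\in\Z).
\end{equation}
The point of this factorization is that only one of the variables $y,z$ is
sheared at a time.

For $v:\T^2\to\g$, the word $\Gamma e^v\Gamma^{-1}$ is a product
$e^{v_{25}}\cdots e^{v_1}$ with $v_{13}=v$. Fix bump functions
$\rho_1,\dots,\rho_{25}$ of integral one, whose supports lie in disjoint
subintervals of $(0,1)$ in increasing order. To {\em perform} the word in the
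time interval $[i/\Lambda,(i+1)/\Lambda]$ means to solve there
\begin{equation} \label{perform}
\partial_tH\,H^{-1}=\Lambda\sum_{l=1}^{25}\rho_l(\Lambda t-i)\,v_l .
\end{equation}
This multiplies $H$ on the left by the word.

\bigskip
\noindent
{\bf Parameters.} Fix cut-off functions $\zeta_1,\zeta_2$ supported in
$(\frac15,\frac45)$, with $\zeta_2=1$ on $[\frac25,\frac35]$ and $\zeta_1=1$ on
the support of $\zeta_2$. Consider $\beta^{\pm1}$, the function $\rho_{13}$
on $\R$, and the functions
\begin{equation} \label{model}
(\sigma,s,y)\mapsto\zeta(\sigma-s/J)\,\rho_l(s)\,w(y)
\end{equation}
on $\R\times\T\times\T$. Here $0\leq s<1$, $J\geq10$, $w$ is one of
$g_\nu,\chi_\nu$, and $\zeta(\sigma)$ is one of $\zeta_1(\sigma)$,
$\sigma\zeta_1(\sigma)$, $\zeta_2(\sigma)$. The Fourier transforms of all these
functions decay rapidly, uniformly in $J$. By a diagonal argument there is a
nondecreasing sequence of integers $P_j=N_j^{o(1)}$ such that these transforms
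are $O(N_j^{-\infty})\,|\xi|^{-10}$ for $|\xi|\geq P_j/2$.

Let $k_j\to\infty$ be a nondecreasing sequence of positive integers. Put
$$
K_j=8\,(5k_{j+2}P_{j+2})^{k_{j+2}+8},
$$
and define, by induction on $\mu\geq1$ for all $j$ at once,
$$
D_{j,1}=K_jP_j,\qquad \Lambda_{j,\mu}=10\mu K_jD_{j+2,\mu},\qquad
D_{j,\mu+1}=\Lambda_{j,\mu}P_j .
$$
Finally let
$$
\cS_j(\mu)=\Big\{n_0+\sum_{\nu=1}^{k_j}n_\nu\Lambda_{j,\nu}\ :\
n_0,n_\nu\in\Z,\ |n_0|\leq\mu D_{j,\mu},\ |n_\nu|\leq\mu P_j\Big\}.
$$
The numbers $D_{j,\mu}$ are nondecreasing in both indices. So the symmetric sets
$\cS_j(\mu)$ satisfy
\begin{equation} \label{sum}
\cS_j(\mu)+\cS_j(\mu')\subset\cS_j(\mu+\mu').
\end{equation}
If the $k_j$ were bounded, all these quantities would be $N_j^{o(1)}$ for
bounded $\mu$. Hence we can let $k_j$ grow so slowly that $K_j$, and the elements
of $\cS_{j+i}(\mu)$ for $0\leq i\leq2$ and $\mu\leq k_{j+2}+1$, have size
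$N_j^{o(1)}$. Below, $C(k)$ denotes constants depending only on $k$ and $\beta$.
We also take the growth so slow that $C(k_j)=N_j^{o(1)}$.

Let $\varepsilon_j=Q_j^{-\eta}$, with $\eta>0$ so small that
$\varepsilon_j\geq N_j^{-1/100}$. This sequence decreases, and
$\varepsilon_j^{k_j}=O(N_j^{-\infty})$.

\begin{definition}
$\cK_j$ is the compact set of tuples $(a_\mu)_{1\leq\mu\leq k_j+1}$ of
$\g$-valued trigonometric polynomials on $\T^3$ such that
$\|a_\mu\|\leq N_j^{1.01}\varepsilon_j^{\mu-1}$ and every mode
$pt_j+my_j+nz_j$ of $a_\mu$ satisfies
$$
p\in\cS_j(\mu),\qquad |m|\leq P_j,\qquad n\in\cS_{j+1}(\mu).
$$
We denote the tuple and the sum $\sum a_\mu$ by the same letter $a$.
\end{definition}

We now fix $j$ and write $N=N_j$, $k=k_j$, $\varepsilon=\varepsilon_j$. We use
{\em flow box coordinates}: $(t,y,z)\in[0,1]\times\T^2$ stands for the point
whose coordinates of level $j$ are $(t,y+tb_j,z+tc_j)$. Put
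$$
M_i=\lfloor N^{0.93+3\delta i}\rfloor\quad(1\leq i\leq12),\qquad
I^+=\{1,\dots,6\},\quad I^-=\{7,\dots,12\},
$$
and define torus valued functions of $(y,z)$ by
$$
\Psi^\pm=\big(2M_i(y+z)\big)_{i\in I^\pm},\quad
x^0=\big(y,z,\tfrac N2y,\tfrac N2z\big),\quad
x^\pm=\big(x^0,(M_iy,M_iz)_{i\in I^\pm}\big).
$$
The sign $+$ is called {\em idle} for $t\in[\frac12,1]$, and the sign $-$ for
$t\in[0,\frac12]$.

\begin{proposition} \label{p1}
For large $j$ and each sign there is a continuous map $\cK_{j+1}\to\cK_j$,
$a'\mapsto a$, and for each $a'$ a map $F:\T^3\to G$, with the following
properties, uniformly in $a'$ and $t$.
\begin{enumerate}
\item[(a)] $F\star(a'/\tau_{j+1})-a/\tau_j$ is negligible.
\item[(b)] $F$ has frequency $\leq N$ in the coordinates of level $j$.
\item[(c)] For each $t$ we have $F(t,y,z)=Y\cdot V(x^\pm)$. Here $Y$ is a
$G$-valued function of frequency $\leq N$ of $y$ alone or of $z$ alone, and
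$V:\T^{16}\to G$ has frequency $\leq1$.
\item[(d)] If the sign is idle at $t$, then
$F(t,y,z)=\beta(\Psi^\pm+{\rm const})\,V_0(x^0)$, where $V_0:\T^4\to G$ has
frequency $\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the sign from $\Psi^\pm$ and $I^\pm$.

\smallskip
\noindent
{\bf Step 1. The return map to be realized.}
By (\ref{coord}), the point $(0,y,z)$ has the coordinates
\begin{equation} \label{section}
\theta'=(t',y',z')=(z,\ y-Nz,\ -Ny)
\end{equation}
in level $j+1$. Let $W_t(\theta')$ be the solution of
$\partial_tW=c_j\,a'(\theta'+t\tau_j\omega)\,W$ with $W_0=1$. For large $j$,
\begin{equation} \label{gain}
c_j\|a'_\mu\|\leq N^{-2}N^{1.515}\varepsilon^{\mu-1}\leq\varepsilon^\mu .
\end{equation}
So $W$ has frequency $\leq1$ as a function of $(t,\theta')\in[0,1]\times\T^3$.
The return map to $\{t=0\}$ translates $\Psi$ by the vector
$\lambda=(2M_i(b_j+c_j))_{i\in I}$, and $|\lambda|=O(N^{-0.03})\leq\varepsilon$.
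Treating $\theta'$ and $\Psi$ as independent variables, define $U:\T^9\to G$ by
$$
U(\theta',\Psi)=\beta(\Psi+\lambda)\,W_1(\theta')\,\beta(\Psi)^{-1}.
$$

\smallskip
\noindent
{\bf Step 2. Factorization of $U$.}
Say that a function on $\T^9$ has {\em order} $\mu$ if, up to $O(N^{-\infty})$ in
the supremum norm, it is a sum $\sum_{\nu=\mu}^kw_\nu$, where
$\|w_\nu\|\leq C(k)\varepsilon^\nu$ and the modes of $w_\nu$ lie in
$$
\cS_{j+1}(\nu)\times[-\nu P_{j+1},\nu P_{j+1}]\times\cS_{j+2}(\nu)
\times[-2\nu P_j,2\nu P_j]^6 .
$$
By (\ref{sum}) orders add under products, the terms of order above $k$ being
$O(N^{-\infty})$. Expand $W_1$ in iterated integrals, use (\ref{gain}), and
truncate $\beta^{\pm1}$ at $P_j$. This shows that $U-1$ has order $1$.

Suppose that $U_\mu$ is $G$-valued and that $U_\mu-1$ has order $\mu\leq k$,
starting with $U_1=U$. Then $\log U_\mu$ has order $\mu$. Taking imaginary parts,
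we may assume that its leading term $w_\mu$ is $\g$-valued. Now
$\g=(\R+\R\qi)\qj\oplus\R\qi$, and $\R\qi\subset(\R+\R\qj)\qi$. We expand the two
components of $w_\mu$ in Fourier series, with imaginary units $\qi$ and $\qj$
respectively. This writes $w_\mu$ as a sum of $\g$-valued terms
\begin{equation} \label{term}
\gamma(t')\,e^{2\pi(m'y'+n'z'+\kappa\cdot\Psi)Z}E,\qquad
|m'|\leq\mu P_{j+1},\ \ n'\in\cS_{j+2}(\mu),\ \ |\kappa|_\infty\leq2\mu P_j .
\end{equation}
Here $(Z,E)$ is an axis, and $\gamma$ has values in $\R+\R Z$ and modes in
$\cS_{j+1}(\mu)$. The sum of the norms of these terms is at most
$C(k)\varepsilon^\mu$. Let $\Pi_\mu$ be the product of their exponentials, in
any fixed order. Then $\Pi_\mu-1-w_\mu$ has order $2\mu$. Hence, putting
$U_{\mu+1}=U_\mu\Pi_\mu^{-1}$, we find that $U_{\mu+1}-1$ has order $\mu+1$.

By (1) we conclude that
$$
U=U_{k+1}\Pi_k\cdots\Pi_1,\qquad \log U_{k+1}\ \mbox{negligible}.
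$$
The coefficients $\gamma$ are polynomial in the tuple $a'$, and so depend on it
continuously.

\smallskip
\noindent
{\bf Step 3. The schedule.}
Write each $n'\in\cS_{j+2}(\mu)$, in one fixed way, as
$n_0+\sum n_\nu\Lambda_{j+2,\nu}$. A {\em block} is a choice of $\mu\leq k$, of an
axis, and of $m'$, $\kappa$ and $(n_\nu)_{\nu\geq1}$ in their ranges. Thus only
$n_0$ varies within a block. There are at most $K_j/8$ blocks. Assign them, in
increasing order of $\mu$, to distinct intervals $[b/K_j,(b+1)/K_j]$. These are
taken in $[0,\frac18]$ for the sign $+$, and in $[\frac12,\frac58]$ for the
sign $-$. Divide the interval of a block into $J=10\mu D_{j+2,\mu}$ {\em slots}
of length $1/\Lambda_{j,\mu}$. To the slot number $i$, where $0\leq i<J$, we
attach $\sigma=i/J$ and $n_0=i-J/2$, and hence a value of $n'$. Each term
(\ref{term}) now has its own slot, in which $\frac25\leq\sigma\leq\frac35$. In
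the remaining slots put $\gamma=0$. The factors of $\Pi_\mu$ are understood to be
applied in the order of their slots.

Under the substitution (\ref{section}) and $\Psi=\Psi(y,z)$ we have
$$
m'y'+n'z'+\kappa\cdot\Psi=e_0y+2my+2nz,
$$
where $e_0\in\{0,1\}$ is the parity of $m'$, and $m,n$ are the integers
\begin{equation} \label{mn}
m=\lfloor m'/2\rfloor-n'\tfrac N2+\sum_{i\in I}\kappa_iM_i,\qquad
n=-m'\tfrac N2+\sum_{i\in I}\kappa_iM_i .
\end{equation}
Define $H(t,y,z)\in G$, starting from $H=1$ at $t=0$, by performing in each slot
the word $\Gamma e^v\Gamma^{-1}$ with
$$
\Gamma=\Gamma\big(\zeta_1(\sigma)m,\ \zeta_1(\sigma)n,\ \tfrac\pi2\zeta_2(\sigma)\big),
\qquad v=\gamma(z)\,e^{2\pi e_0yZ}E .
$$
If $\gamma=0$, the word equals $1$. Otherwise it is the exponential of
(\ref{term}), by (\ref{gamma}). So after the last slot $H=\Pi_k\cdots\Pi_1$.
During the following eighth of $[0,1]$, multiply $H$ on the left by $U_{k+1}$,
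using as generator a fixed bump function of $t$ times $\log U_{k+1}$. At all other
times $H$ is constant. Thus $H=1$ near $t=0$ and $H=U$ near $t=1$. At idle times,
$H=U$ for the sign $+$ and $H=1$ for the sign $-$.

\smallskip
\noindent
{\bf Step 4. The generator.}
We claim that $\partial_tH\,H^{-1}$ differs negligibly from an element
$a\in\cK_j$. The part coming from $U_{k+1}$ is negligible, and we discard it.

Consider first the terms of (\ref{perform}) with $l\neq13$ in one block. Let $s$ be
the fractional part of $\Lambda_{j,\mu}t$. Then $\sigma=(K_jt-b)-s/J$. Moreover $n$
is constant, and $m$ is an affine function of $\sigma$, with coefficients of size at
most $N^{1+o(1)}$. So the sum of these terms over the whole block is a combination
of a bounded number of functions (\ref{model}), evaluated at
$(K_jt-b,\Lambda_{j,\mu}t,y)$ or $(K_jt-b,\Lambda_{j,\mu}t,z)$. Its coefficients lie
in $\g$ and have size at most $N^{1+o(1)}$. By the choice of $P_j$, with a negligible
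error we may retain only the frequencies at most $P_j$ in $y$ and $z$, and in $t$
only the frequencies
$$
p_0+p_1\Lambda_{j,\mu},\qquad |p_0|\leq K_jP_j=D_{j,1},\quad |p_1|\leq P_j .
$$
Let $a_1$ be the sum of these truncations over all blocks.

Next consider the terms with $l=13$ in the blocks with a given $\mu$. Their
frequencies lie in $\{0,\pm1\}$ for $y$, and in $\cS_{j+1}(\mu)$ for $z$. With a
negligible error we may retain in $t$ only the frequencies at most
$\Lambda_{j,\mu}P_j=D_{j,\mu+1}$. Let $a_{\mu+1}$ be the sum of these truncations.

In both cases the truncation in $t$ is made after passing to the coordinates of
level $j$. This passage multiplies a term with frequencies $(m_1,n_1)$ in $(y,z)$
by $e^{-2\pi it(m_1b_j+n_1c_j)}$. Our terms are compactly supported in $0<t<1$, and
$m_1,n_1$ have size $N^{o(1)}$. So the Fourier transform in $t$ is shifted by less
than $1$, which the factor $1/2$ in the choice of $P_j$ absorbs.

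Since $P_j\leq D_{j+1,1}$, all modes lie in the sets required for $\cK_j$. There are
$N^{o(1)}$ slots, so $\|a_1\|\leq N^{1+o(1)}$ and
$\|a_{\mu+1}\|\leq N^{o(1)}\varepsilon^\mu$. Therefore $a\in\cK_j$ for large $j$, and
$a$ depends continuously on $a'$.

\smallskip
\noindent
{\bf Step 5. The conjugacy.}
Put
$$
F(t,y,z)=H(t,y,z)\,\beta(\Psi)\,W_t(\theta')^{-1}.
$$
Near $t=1$ this equals $\beta(\Psi+\lambda)W_1(\theta')W_t(\theta')^{-1}$. By the
cocycle identity for $W$, that is the expression $\beta(\Psi)W_{t-1}(\theta')^{-1}$
formed at the next return $(y+b_j,z+c_j)$. Hence $F$ is a smooth map on $\T^3$.
Differentiating $FW_t=H\beta(\Psi)$ in $t$, we get
$$
\tau_j\,F\star(a'/\tau_{j+1})=\partial_tH\,H^{-1},
$$
which gives (a). Properties (b) and (d) follow from the formula for $F$ and (1).

To see (c), note that at any time at most one triple is under way. Let $Y$ be the
part of it that has been performed. It depends on only one of $y,z$. Every completed
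triple either has $\zeta_2(\sigma)=0$ and equals $1$, or has $\zeta_1(\sigma)=1$. In
the latter case it has the form $\exp(h\chi_\nu(y)e^{2\pi myZ}E)$ or
$\exp(h\chi_\nu(z)e^{-2\pi nzZ}E)$. By (\ref{mn}), $m$ and $n$ are integral
combinations of $1$, $N/2$ and the $M_i$ $(i\in I)$ with coefficients of size
$N^{o(1)}$. So each completed triple is a function of $x^\pm$ of frequency $\leq1$.
The same holds for all the other factors of $Y^{-1}F$, and there are $N^{o(1)}$
factors in all. Now (c) follows from (1).
\end{proof}

\section{Proof of the main theorem}

\noindent
{\bf Step 1. The flow.}
Let Proposition \ref{p1} hold for $j\geq j_0$. An inverse limit of nonempty compact
sets is nonempty. So for each sign there is a sequence $a_j^\pm\in\cK_j$, $j\geq j_0$,
in which $a_j^\pm$ is the image of $a_{j+1}^\pm$. Let $F_j^\pm$ be the corresponding
conjugacies, and put $B_j^\pm=F_{j_0}^\pm\cdots F_{j-1}^\pm$. By (b) and (3),
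$F_i^\pm$ has frequency $\leq Q_{i+1}$ in level $0$. So by (1), $B_j^\pm$ has
frequency $\leq Q_j$ in level $0$.

By (a), consecutive terms of the sequence $B_j^\pm\star(a_j^\pm/\tau_j)$ differ
negligibly. Thus it converges in the $C^\infty$-topology to a map $a^\pm:\T^3\to\g$, and
\begin{equation} \label{limit}
a^\pm=B_j^\pm\star\big(a_j^\pm/\tau_j+\mbox{negligible}\big).
\end{equation}
We regard $a^\pm$ as maps on $\T^d=\T^3\times\T^{d-3}$. Let $\varphi^s$ be the flow
(\ref{flow}), and $X$ its vector field.

\bigskip
\noindent
{\bf Step 2. Absence of slow modes.}
Assume from now on that $j\equiv2\pmod3$, and write $N=N_j$. Then $N_{j-1}\geq N$
and $\frac12N^{0.9}\leq N_{j+1}\leq N^{0.9}$.

\begin{lemma} \label{l1}
Let $1\leq\ell\leq N^\delta$, and let $h:\T^3\to{\rm End}({\mathbb C}^{\ell+1})$ have
frequency $\leq N^\delta Q_j$ in level $0$. Then
$$
\tilde h=\pi_\ell(F_j^-)^{-1}\,h\;\pi_\ell(F_j^+)
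$$
differs negligibly from a trigonometric polynomial of norm $N^{O(1)}$, all of whose
modes $q$ satisfy $\tau_{j+1}|q(\omega)|\geq N^{0.92}$.
\end{lemma}

\begin{proof}
Each entry of $\tilde h$ is a sum of $(\ell+1)^2$ products $h_1\phi$. Here $h_1$ is an
entry of $h$, and $\phi$ is the product of an entry of $\pi_\ell(F_j^-)^{-1}$ and an
entry of $\pi_\ell(F_j^+)$. By (1) and (b), we may discard the modes $q_1$ of $h_1$
with $|q_1|>N^{2\delta}Q_j$, and the modes $q_2$ of $\phi$ having a component larger
than $N^{1+2\delta}$ in level $j$.

Fix $t$. Apply (d) to a sign that is idle at $t$, and (c) to the other sign, and expand
each factor by (1). Up to a negligible error, the modes $(m,n)$ of
$\phi(t,\cdot,\cdot)$ have the form
\begin{equation} \label{modes}
m=m_*+\tfrac N2u+u'+\sum_{i=1}^{12}\kappa_iM_i,\qquad
n=n_*+\tfrac N2v+v'+\sum_{i=1}^{12}\kappa'_iM_i .
\end{equation}
Here $m_*,n_*=O(N^{1+2\delta})$ come from $Y$, so that $m_*n_*=0$. The integers
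$u,u',v,v',\kappa_i,\kappa'_i$ are $O(N^{2\delta})$. The six indices $i$ of the idle
sign enter only through $\pi_\ell\circ\beta$ or its adjoint, which have no constant term
by (2). Therefore $\kappa\neq0$ and $\kappa'\neq0$. Since $M_{i+1}/M_i\sim N^{3\delta}$,
we get
\begin{equation} \label{lac}
N^{0.93}\leq\Big|\sum\kappa_iM_i\Big|,\ \Big|\sum\kappa'_iM_i\Big|\leq N^{0.97}.
\end{equation}
Integrating in $t$, we see that we may also discard the modes $q_2$ of $\phi$ whose
$(y_j,z_j)$-components are not of the form (\ref{modes}).

Let $q=q_1+q_2=pt_j+my_j+nz_j$ be a sum of retained modes, and suppose that
$\tau_{j+1}|q(\omega)|<N^{0.92}$. Then $\tau_j|q(\omega)|\leq1$, and so
$\tau_jq_1(\omega)=O(N^{1+2\delta})$. The components $(p_1,m_1,n_1)$ of $q_1$ in level
$j$ thus satisfy $|p_1|\leq O(N^{1+2\delta})+|m_1|+|n_1|$. By (3) and $N_{j-1}\geq N$ it
follows that $m_1,n_1=O(N^{2\delta})$. So the components $(m,n)$ of $q$ itself have the
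form (\ref{modes}). In particular $m,n=O(N^{1+2\delta})$, and therefore
$p=O(N^{2\delta})$. By (\ref{bc}),
$$
\tau_{j+1}\,q(\omega)=pN^2+mN+n+(pN+m)b_{j+1}+pc_{j+1}.
$$
As $b_{j+1}=O(N^{-0.9})$, we obtain
$$
|pN^2+mN+n|\leq2N^{0.92}.
$$

If $n_*=0$, this puts $\sum\kappa'_iM_i$ within $3N^{0.92}$ of a multiple of $N/2$. If
$m_*=0$, we divide by $N$ and get $pN+m=O(N^{2\delta})$, which puts $\sum\kappa_iM_i$
within $O(N^{2\delta})$ of a multiple of $N/2$. Both cases contradict (\ref{lac}).
\end{proof}

\bigskip
\noindent
{\bf Step 3. Decay of Birkhoff integrals.}

\begin{lemma} \label{l2}
Let $f$ be a function on $\T^d\times G$ with mean zero on each fiber, and let $\psi$ be
a compactly supported function on $\R$. Then for every $A$,
$$
\sup\Big|\int\psi(s/T)\,f\circ\varphi^s\,ds\Big|=O(T^{-A})\qquad(T\to\infty).
$$
\end{lemma}

\begin{proof}
Take the largest $j\equiv2\pmod3$ with $\tau_{j+1}\leq T$. Then
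$T<\tau_{j+4}=N^{O(1)}$, so it suffices to get the bound $O(N^{-\infty})$. Expand $f$ in
its Fourier and Peter--Weyl series. Since $f$ is smooth, it is enough to treat, uniformly,
the functions
$$
f(\theta,g)=e^{2\pi i(q,\tilde q)(\theta)}\,{\rm tr}\big(L\,\pi_\ell(g)\big),\qquad
|q|+|\tilde q|\leq N^\delta,\quad1\leq\ell\leq N^\delta,
$$
where $L$ is a constant matrix of norm at most one. By (\ref{extra}) and (1), the function
$$
h=e^{2\pi iq^{(j+1)}}\,\pi_\ell(B_j^-)^{-1}\,L\,\pi_\ell(B_j^+)
$$
on $\T^3$ satisfies the hypothesis of Lemma \ref{l1}.

Along an orbit write $g=B^+_{j+1}\,\tilde g\,(B^-_{j+1})^{-1}$, and use the time
$s'=s/\tau_{j+1}$. Then
$$
f=e^{i(\alpha_0+\alpha_1s')}\,{\rm tr}\big(\tilde h\,\pi_\ell(\tilde g)\big),
$$
with real constants $\alpha_0,\alpha_1$, and $|\alpha_1|\leq1$ by (\ref{extra}). By
(\ref{limit}), $\tilde g$ solves $d\tilde g/ds'=\tilde a^+\tilde g-\tilde g\,\tilde a^-$,
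where $\tilde a^\pm$ differs negligibly from $a^\pm_{j+1}$. The polynomial $a^\pm_{j+1}$
has norm $O(N_{j+1}^{1.01})=O(N^{0.909})$, and its modes have size $N^{o(1)}$ in level
$j+1$. Hence, by (1), the $r$-th derivative in $s'$ of
$$
\psi(s/T)\,e^{i\alpha_1s'}\,\pi_\ell(\tilde g)
$$
is at most $C_rN^{(0.91+o(1))r}$. On the other hand, each mode retained in Lemma \ref{l1}
oscillates along the orbit with speed at least $N^{0.92}$. Every integration by parts
therefore gains a factor $N^{-0.01+o(1)}$, and the lemma follows.
\end{proof}

\bigskip
\noindent
{\bf Step 4. The cohomological equation.}
Let $f$ be any function on $\T^d\times G$. Its mean over the fibers is a function on
$\T^d$, which has the form $X(u)+c$ by (4). So we may assume that $f$ has mean zero on each
fiber. Fix a bump function $\chi$ of integral one, and put
$$
f_T=\frac1T\int\chi(s/T)\,f\circ\varphi^s\,ds .
$$
By Lemma \ref{l2}, $f_T\to0$ uniformly. Let $\psi$ be the compactly supported primitive of
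$\chi(s)-\frac12\chi(s/2)$, and put
$$
u_T=-\int\psi(s/T)\,f\circ\varphi^s\,ds,\qquad
u_0=-\int\chi(s)\int_0^sf\circ\varphi^r\,dr\,ds .
$$
Then $X(u_T)=f_T-f_{2T}$ and $X(u_0)=f-f_1$.

On the fibers, $\varphi^s$ is a left and right multiplication by products of at most
$|s|+1$ $G$-valued functions with bounded derivatives. So $f\circ\varphi^s$ has
$C^r$-norm $O((1+|s|)^r)$, and $u_T$ has $C^r$-norm $O(T^{r+1})$. Interpolating with
Lemma \ref{l2}, we find that every $C^r$-norm of $u_T$ decays faster than any power of $T$.
Hence
$$
u=u_0+\sum_{i\geq0}u_{2^i}
$$
is smooth, and $X(u)=f$. This proves Theorem \ref{t1}.

\bigskip

\begin{proof}[Proof of Corollary \ref{c1}]
The manifold $\T^{n-3}\times S^3$ is not a torus, so Katok's conjecture fails for
$n\geq6$. Our flow preserves the Haar measure. If $v$ is a distribution with $X(v)$ smooth,
then $X(v)$ has mean zero and equals $X(u)$ for a smooth $u$. The distribution $v-u$
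annihilates all functions of mean zero, and so it is constant. Thus $X$ is globally
hypoelliptic.

Finally, the return map $\phi$ to the section $\{t_0=0\}=\T^{d-1}\times S^3$ is the
restriction of $\varphi^1$. Given a function $f$ on the section, define $\tilde f$ by
$\tilde f(\varphi^s(x))=\rho_1(s)f(x)$ for $0\leq s\leq1$. Write $\tilde f=X(u)+c$.
Integration over $0\leq s\leq1$ gives $f=u\circ\phi-u+c$.
\end{proof}

\end{document}
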